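\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\title{Homotopic simple loops on Heegaard surfaces of large distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two simple loops on a Heegaard surface are homotopic in the ambient $3$-manifold, provided that the Hempel distance exceeds an absolute constant. We also determine the mapping classes of the surface that are realized by homotopy motions, and the end invariants of the holonomy representation.
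\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K(r)$ be a hyperbolic $2$-bridge link other than the Whitehead link. Lee and Sakuma \cite{LS1,LS2} proved the following criterion for unoriented simple loops $\alpha_s,\alpha_{s'}$ on the bridge sphere that are not null-homotopic in the link complement:
\begin{equation}\label{eq:LS}
\alpha_s\simeq\alpha_{s'}\ \text{ in } S^3-K(r)\quad\Longleftrightarrow\quad s'\in\hat\Gamma_r\,s .
\end{equation}
The group $\hat\Gamma_r$ is induced by those homeomorphisms of the two tangles that are homotopic to the identity. In \cite{LS3} they used this classification to prove the convergence of a McShane series for the cusp shape, and to identify the end invariants of the holonomy with the limit set of $\hat\Gamma_r$.

Every Heegaard splitting has a group $G$ that corresponds to $\hat\Gamma_r$. Minsky \cite[Question 5.4]{Go} asked when it accounts for the null-homotopic simple loops. Ohshika and Sakuma \cite{OS} asked whether the rest of the $2$-bridge picture persists in higher genus. Koda and Sakuma \cite[Questions 0.2 and 0.3]{KS} asked how far homotopy classes are from being orbits, and when $G$ contains every mapping class that can be realized by moving the surface through a homotopy.

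The closest earlier results are as follows. Bowditch, Ohshika and Sakuma \cite{OS} decomposed the orientation-preserving analogue of $G$ as a free product when the Hempel distance is large in terms of the genus (see also \cite{BF,KS}). Assuming bounded combinatorics as well, Ohshika and Sakuma found an open set of projective laminations in which no two simple loops are homotopic. Koda and Sakuma showed that $G$ misses some homotopy motions when the splitting comes from an open book of a manifold with an aspherical summand.

Our aim is to extend \eqref{eq:LS} to all simple loops on all Heegaard surfaces whose distance exceeds a constant independent of the genus (Theorem \ref{main1}). No bound on the combinatorics is assumed. The null-homotopic loops appear along the way as the degenerate case. We deduce that $G$ is the full group of mapping classes realized by homotopy motions (Theorem \ref{main2}), and that its limit set is the set of end invariants (Theorem \ref{main3}).

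As in \cite{LS1,LS2}, the method is small cancellation. Here it is applied to the preimage of the Heegaard surface in a singular disk or annulus, instead of to a presentation. The proofs of Theorems \ref{main1} and \ref{main2} use no hyperbolic structure on the closed manifold.

Section \ref{sec:statement} states the results. Section \ref{sec:levels} extracts a sequence of well separated scales from a Heegaard diagram, and Section \ref{sec:bands} studies long bands in a handlebody. In Section \ref{sec:proof} we reduce the main theorems to two key lemmas, which are proved in Sections \ref{sec:key1} and \ref{sec:key2}. Section \ref{sec:ends} treats end invariants, and Section \ref{sec:discussion} contains remarks and questions.

\section{Statement of the main results}\label{sec:statement}

Let $M=H_+\cup_\Sigma H_-$ be a Heegaard splitting of genus $g\ge2$ of a closed orientable $3$-manifold. A \emph{simple loop} is an essential simple closed curve on $\Sigma$, taken up to isotopy. Loops are oriented whenever we speak of homotopies. We write $d$ for the distance in the curve graph of $\Sigma$. Let $\Delta_\pm$ be the set of \emph{meridians} of $H_\pm$, that is, of simple loops bounding disks in $H_\pm$, and put $\Delta=\Delta_+\cup\Delta_-$. The \emph{Hempel distance} of the splitting is $d(\Delta_+,\Delta_-)$ \cite{He}.

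Mapping classes are allowed to reverse orientation. Let $G_\pm$ be the group of mapping classes of $\Sigma$ that extend to homeomorphisms of $H_\pm$ homotopic to the identity, and let $G=\langle G_+,G_-\rangle$. Following \cite{KS}, let $\Gamma(M,\Sigma)$ be the group of mapping classes $\psi$ such that $\iota\circ\psi$ is homotopic to the inclusion $\iota\colon\Sigma\to M$. Then $G\le\Gamma(M,\Sigma)$, and both groups preserve the homotopy class in $M$ of every loop.

For a single handlebody we need a well-known case of Johannson's deformation theorem (\cite[Theorem 24.2]{Jo}; see \cite[Chapter 5]{CM} for pared manifolds).

\begin{theorem}\label{johannson}
Let $u$ be a simple loop with $d(u,\Delta_+)\ge3$. Every simple loop $u'$ homotopic to $u$ in $H_+$ belongs to $G_+u$.
\end{theorem}

Indeed, each essential annulus in $H_+$ is disjoint from a meridian. By the loop and annulus theorems, $(H_+,u)$ is therefore an acylindrical pared manifold with incompressible free boundary. So $u$ is neither a proper power nor conjugate into a proper free factor, and hence $(H_+,u')$ is also pared with incompressible free boundary. The identity is homotopic to a homotopy equivalence between these pairs, which Johannson's theorem deforms to a homeomorphism.

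\begin{theorem}\label{main1}
Suppose that the Hempel distance is at least $15000$, and let $\gamma,\gamma'$ be simple loops.
\begin{enumerate}
\item Suppose that $\gamma$ is not null-homotopic in $M$. Then $\gamma$ and $\gamma'$ are homotopic in $M$ if and only if there are $\varphi,\varphi'\in G$ such that $\varphi\gamma$ and $\varphi'\gamma'$ are homotopic in $H_+$ or in $H_-$.
\item Suppose that $d(G\gamma,\Delta)\ge3$. Then $\gamma$ and $\gamma'$ are homotopic in $M$ if and only if $\gamma'\in G\gamma$.
\item The loop $\gamma$ is null-homotopic in $M$ if and only if $\gamma\in G\Delta$.
\end{enumerate}
\end{theorem}

The hypothesis in (2) cannot be dropped; see Section \ref{sec:discussion}.

\begin{theorem}\label{main2}
Suppose that the Hempel distance is at least $15000$. A mapping class that preserves the homotopy class in $M$ of every simple loop belongs to $G$. Moreover,
\[
\Gamma(M,\Sigma)=G=G_+*G_- .
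\]
\end{theorem}

The bound on the distance is assumed for the rest of the paper.

\section{Levels of a Heegaard diagram}\label{sec:levels}

Choose $\alpha\in\Delta_+$ and $\beta\in\Delta_-$ with the \emph{least possible} intersection number $N$. Realize them as geodesics in a hyperbolic metric on $\Sigma$, and call their lifts to $\HH^2$ \emph{$\alpha$-lines} and \emph{$\beta$-lines}. They cut $\Sigma$ into polygons, called \emph{faces}. By Euler's formula, the faces that are not quadrilaterals have at most $12g-12$ sides on $\alpha$ in total.

For a path or loop $\sigma$, let $h(\sigma)$ and $v(\sigma)$ be its numbers of crossings with $\alpha$ and with $\beta$. Paths are tacitly put in general position, so that an arc of $\alpha$ has $h=0$ and an arc of $\beta$ has $v=0$. A path is \emph{taut} if its lift to $\HH^2$ crosses no $\alpha$-line or $\beta$-line twice. Geodesics are taut. Unless otherwise stated, simple loops are represented by geodesics, and a subpath of a loop may run around it several times.

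Suppose that $\alpha$ is cut into $p$ arcs and that $\sigma$ is taut with $h(\sigma)>p$. Two of the first $p+1$ crossing points lie in the same arc. Joining them inside this arc produces a loop, which is essential because $\sigma$ is taut. We call this operation \emph{closing up} $\sigma$. Note also that the image of any essential loop contains a simple loop with no greater $h$ and $v$.

The next lemma is a form of the estimates in \cite{Ao,Bo3}. It is the reason why our constant does not depend on $g$.

\begin{lemma}\label{log}
Let $\kappa=2g-2$ and $k\ge1$. If two simple loops $a,b$ have intersection number $n\le\kappa^k$, then $d(a,b)\le2k$.
\end{lemma}

\begin{proof}
If $n\le\kappa$, then $a$ and $b$ do not fill, so $d(a,b)\le2$. Otherwise choose an arc $I\subset a$ containing exactly $\kappa$ points of $b$. These points cut $b$ into $\kappa$ arcs, one of which meets $a$ at most $(n-\kappa)/\kappa$ times in its interior. Close it up in $I$. The resulting simple loop meets $b$ at most $\kappa$ times and $a$ at most $n/\kappa$ times. Now use induction on $k$.
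\end{proof}

Put $K=100g$. The sets $\SSS(\nu)$ in the following proof are modelled on those of Bowditch \cite{Bo2}.

\begin{proposition}\label{levels}
There are real numbers $N=\nu_0>\nu_1>\dots>\nu_{54}=1$ with the following properties. Put $\eta_j=N/\nu_j$, and call an essential loop \emph{short at level $j$} if $v\le K\nu_j$ and $h\le K\eta_j$.
\begin{enumerate}
\item We have $\nu_j\ge K\nu_{j+1}$, and some simple loop is short at each level.
\item Two loops that are short at different levels intersect.
\item No essential loop has both $h\le K\eta_j$ and $v\le K\nu_{j+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $1\le\nu\le N$, let $\SSS(\nu)$ be the set of simple loops with $v\le K^2\nu$ and $h\le K^2N/\nu$. Cut $\alpha$ into at most $2N/\nu$ arcs, each with $v\le2\nu$, and close up a path along $\beta$. This gives a simple loop with $v\le2\nu$ and $h\le3N/\nu$. It lies in $\SSS(\nu')$ whenever $1/K\le\nu'/\nu\le K$.

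Next, $\SSS(\nu)$ has diameter at most $136$. Let $x,y\in\SSS(\nu)$; we may assume $p=h(x)+h(y)>0$. The points of $x\cup y$ cut $\alpha$ into $p\le2K^2N/\nu$ arcs. By averaging, some path made of $p$ consecutive arcs of $\beta-\alpha$ meets $x\cup y$ at most $p\cdot2K^2\nu/N\le4K^4$ times. Close it up. Since $4K^4\le\kappa^{34}$, Lemma \ref{log} shows that we get a simple loop within distance $68$ of both $x$ and $y$.

Thus $F(\nu)=d(\alpha,\SSS(\nu))$ changes by at most $136$ when $\nu$ changes by a factor of at most $K$. Also $F(N)=0$ and $F(1)\ge15000-136>274\cdot54$. Decrease $\nu$ from $N$ to $1$ in such steps. For $1\le j\le53$, let $\nu_j$ be the first value with $F\ge274j$. For $j\le53$ the loops of $\SSS(\nu_j)$ have distance from $\alpha$ in $[274j,274j+272)$. So the sets $\SSS(\nu_0),\dots,\SSS(\nu_{54})$ are at mutual distance at least $2$. This gives (1) and (2). For (3), apply (2) to two parallel copies of a simple subloop.
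\end{proof}

A taut path is \emph{flat at level $j$} if $v\le\nu_j$ and $h\ge4\eta_j$. It is \emph{steep at level $j$} if $h\le\eta_j$ and $v\ge4\nu_j$. A simple loop is \emph{horizontal at level $j$} if it has no subpath that is steep at level $j$, and \emph{vertical at level $j$} if it has no subpath that is flat at level $j$. A loop horizontal at level $j$ is horizontal at all levels $i\le j$.

Every statement below has a \emph{mirror statement}, obtained by exchanging
\[
H_+\leftrightarrow H_-,\qquad \alpha\leftrightarrow\beta,\qquad h\leftrightarrow v,\qquad \eta_j\leftrightarrow\nu_{54-j}.
\]
Under this exchange, horizontal at level $j$ becomes vertical at level $54-j$.

\begin{lemma}\label{cross}
If $\sigma$ is steep at level $i$ and $\mu$ is flat at a level $j>i$, then $\sigma$ and $\mu$ intersect.
\end{lemma}

\begin{proof}
Suppose not. Cut $\beta$ at the points of $\mu$, and further so that each arc has $h\le2\eta_i$. At most $3\nu_i$ arcs are needed. Closing up $\sigma$ gives a loop $x$ disjoint from $\mu$, with $v\le4\nu_i$ and $h\le3\eta_i$. Now cut $\alpha$ at the points of $x$, and further so that each arc has $v\le2\nu_j$. At most $3\eta_j$ arcs are needed. Closing up $\mu$ gives a loop that is short at level $j$ and disjoint from $x$. This contradicts Proposition \ref{levels}(2).
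\end{proof}

\begin{lemma}\label{horizontal}
Let $e$ and $e'$ be simple loops.
\begin{enumerate}
\item If $e$ has a subpath that is flat at level $j+1$, then $e$ is horizontal at level $j$.
\item If $e$ is horizontal at level $j\ge2$ and $d(e,e')\le1$, then $e'$ is horizontal at level $j-2$.
\item If $e$ is horizontal at level $j$, if $e'$ is vertical at a level $i<j$, and if $v(e')\le v(e)$, then $h(e')<h(e)$. In particular $e\ne e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{cross} to parallel copies of $e$. If $e$ is horizontal at level $j$, then $h(e)>0$, and every subpath with $h=\lfloor\eta_j\rfloor$ has $v<4\nu_j$. Such a subpath is flat at level $j-1$, so Lemma \ref{cross} gives (2). The same bound gives $v(e)\le8(\nu_j/\eta_j)h(e)$. Its mirror is $h(e')\le8(\eta_i/\nu_i)v(e')$. Since $64/K^2<1$, we get (3).
\end{proof}

\begin{lemma}\label{grid}
If each of at least $\eta_{j+1}$ distinct $\alpha$-lines crosses each of $q$ distinct $\beta$-lines, then $q<\nu_j$.
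\end{lemma}

\begin{proof}
Suppose $q\ge\nu_j$. The four outermost lines bound a convex quadrilateral $B$, and every line entering $B$ joins opposite sides. So $B$ is tiled like a rectangle in the integer lattice. Any block of more than $N$ vertices of $B$ contains two vertices related by a nontrivial deck transformation. On the part of $B$ that it carries into $B$, this transformation acts as a translation or a half-turn of the lattice. A half-turn is impossible, as it would have a fixed point.

Apply this to central blocks of sizes $\lceil4\eta_j\rceil\times\lceil\nu_j/3\rceil$ and $\lceil\eta_{j+1}/3\rceil\times\lceil4\nu_{j+1}\rceil$. We obtain translations $f$ and $f'$, each moving by at most a third of the size of $B$ in each direction. Hence $ff'$ and $f'f$ agree at some vertex. So $f$ and $f'$ commute, and they are powers of one element of $\pi_1(\Sigma)$. Its closed geodesic has $h\le4\eta_j$ because of $f$, and $v\le4\nu_{j+1}$ because of $f'$. This contradicts Proposition \ref{levels}(3).
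\end{proof}

\begin{lemma}\label{follow}
Let $j\ge1$, and let $\sigma$ be taut with $v(\sigma)\le\nu_j$ and $h(\sigma)\ge\eta_j$. Then a lift of $\sigma$ and some $\beta$-line cross at least $\eta_{j-1}$ common $\alpha$-lines.
\end{lemma}

\begin{proof}
Call a point of $\sigma\cap\alpha$ \emph{singular} if an arc of $\alpha$ with $v\le\nu_j+2$ joins it to a side of a non-quadrilateral face. Take $12g$ consecutive blocks of $\lceil\eta_{j-1}\rceil$ crossing points. If each block contained a singular point, two of these points would be near the same side. Joining them would give an essential loop with $h\le24g\eta_{j-1}$ and $v\le3\nu_j+4$, contradicting Proposition \ref{levels}(3). So some block has no singular point.

In $\HH^2$, let $\lambda$ be a $\beta$-line adjacent to the first point of this block. Suppose that $\lambda$ crosses the $\alpha$-line through some point $x$ of the block. Every $\beta$-line between $\lambda$ and $x$ has been crossed by $\sigma$. As $x$ is not singular, both $\lambda$ and $\sigma$ enter one row of quadrilaterals, which extends too far for $\sigma$ to leave through its ends. So they cross the same next $\alpha$-line. The lemma follows by induction.
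\end{proof}

\section{Bands in a handlebody}\label{sec:bands}

Let $F=\pi_1(H_+)$, let $D\subset H_+$ be a disk bounded by $\alpha$, and let $P$ be the boundary of the universal cover of $H_+$. We identify $P$ with $S^2-\partial F$, where $\partial F$ is the Cantor set of ends of $F$. The lifts of $\alpha$ to $P$ will be called \emph{circles}. They cut $P$ into \emph{pieces}. The boundary circles of a piece are infinite in number and accumulate at each of its ends. The circles are the edges of the dual tree $T$, and $F$ permutes them freely and transitively.

For points $x,y$ on a circle, let $|x-y|\le N/2$ be the smaller value of $v$ on the two arcs between them. The proof of (1) below is the exchange argument behind Maskit's planarity theorem \cite{Ma}.

\begin{lemma}\label{systole}
\begin{enumerate}
\item Every essential loop in $P$ has $v\ge N$.
\item Every path in $P$ joining points $x,y$ of one circle has $v\ge|x-y|$.
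\item Every taut path in $P$ that crosses some circle twice has a subpath with $h=0$ and $v\ge N/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a closed geodesic $\ell$ in $P$ minimizing $(v,\text{length})$ lexicographically. It is simple. Suppose that it crosses a translate. By planarity the two cross at least twice. Let $a$ be a least arc among those into which they cut each other, say on the translate. The endpoints of $a$ cut $\ell$ into two arcs, each at least as large as $a$. One of these arcs forms an essential loop with $a$, and straightening its corners contradicts minimality. So $\ell$ projects to a simple loop, which is a meridian by Dehn's lemma. The choice of $(\alpha,\beta)$ gives (1).

A path from $x$ to $y$ is either homotopic to the shorter arc, which is taut, or forms an essential loop with it. In the second case it has $v\ge N-|x-y|\ge N/2$. This proves (2). For (3), take two consecutive crossings with the same circle; tautness forces the second case.
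\end{proof}

In particular, each lift of $\beta$ traces a line in $T$.

A \emph{band of length $k$} is a pair of taut paths $\sigma,\sigma'$ in $P$ that start on a circle $m_0$, cross circles $m_1,\dots,m_{k-1}$ in order, and end on $m_k$, where the $m_i$ are distinct. Let $x_i,y_i$ be their points on $m_i$, and let $I_i$ be a shorter arc of $m_i$ between these points. The band is \emph{parallel} if, for all $i<i'$, the parts of $\sigma,\sigma'$ between $m_i$ and $m_{i'}$ form a null-homotopic loop in $P$ together with $I_i$ and $I_{i'}$.

The next lemma is a combinatorial counterpart of Thurston's uniform injectivity theorem \cite{Th}.

\begin{lemma}\label{band}
A band of length $k\ge\eta_3$ with $v_0=v(\sigma)+v(\sigma')\le\nu_2$ is parallel, and all $v(I_i)$ are less than $N/2$. If moreover $k\ge\eta_{j+1}$, then
\begin{equation}\label{eq:thin}
v(I_0)+v(I_k)\le v_0+2\nu_j .
\end{equation}
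\end{lemma}

\begin{proof}
First note that \eqref{eq:thin} holds for any parallel band of length at least $\eta_{j+1}$. To see this, lift the null-homotopic loop to $\HH^2$. A $\beta$-line that meets just one of $I_0,I_k$ meets $\sigma$ or $\sigma'$. By Lemma \ref{grid}, fewer than $\nu_j$ lines meet both.

By Lemma \ref{systole}(2), any two of the numbers $|x_i-y_i|$ differ by at most $v_0$. If one of them is less than $N/2-2v_0$, then all the loops in the definition have $v<N$, and the band is parallel by Lemma \ref{systole}(1). It remains to exclude the case where $|x_i-y_i|\ge N/2-2v_0$ for all $i$.

Fix $i$ in the middle third of $[0,k]$. Let $J$ be one of the two arcs of $m_i$ consisting of points at distance between $N/5$ and $3N/10$ from $x_i$. Then $J$ is steep at level $1$, and the middle third of $\sigma$ is flat at level $2$. By Lemma \ref{cross} their projections to $\Sigma$ meet. So a translate $(\tau,\tau')$ of the band crosses $m_i$ within its own middle third, at points $x'\in J$ and $y'$. Reverse it if necessary, so that both bands cross $m_i$ in the same direction.

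The points $x_i,x',y_i,y'$ occur in this cyclic order, at mutual distances greater than $2v_0$. By Lemma \ref{systole}(2), the four paths are disjoint beyond $m_i$. They therefore cross the same circles as long as both bands last. Otherwise, at the first step where the bands reach different circles, we could join $\sigma$ to $\sigma'$ along one circle and $\tau$ to $\tau'$ along the other. This would give two disjoint paths with linked endpoints in a disk bounded by $m_i$.

So $\sigma$ and $\tau$ contain a band of length at least $\eta_2$, with $v\le2v_0$, whose initial points are at distance between $N/5$ and $3N/10$. It is parallel by the second paragraph. Now \eqref{eq:thin} gives $N/5\le2v_0+2\nu_1$, which is false.
\end{proof}

\begin{lemma}\label{rigid}
\begin{enumerate}
\item If a simple loop is horizontal at level $1$, then its lifts trace lines in $T$, so it is not null-homotopic in $H_+$.
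\item If a simple loop $e$ is horizontal at level $5$, then $d(e,\Delta_+)\ge3$.
\item If two simple loops are horizontal at level $4$ and homotopic in $H_+$, then they are isotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{systole}(3), and (2) follows from (1) and Lemma \ref{horizontal}(2). In (3), the loops have lifts tracing the axis of the same element of $F$. Along any $\lceil\eta_3\rceil$ steps these lifts form a band with $v<8\nu_4$, which is parallel. The resulting quadrilaterals, taken over one period, give a homotopy in $\Sigma$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{sec:proof}

Let $\gamma$ be any loop in $H_+$. An \emph{axis of $\gamma$} is the axis in $T$ of an element of its conjugacy class, if there is one. The \emph{depth} $\dep_+(\gamma)$ is the largest $j\le53$ such that an axis of $\gamma$ has at least $\eta_j$ edges in common with an axis of $\beta$. We put $\dep_+(\gamma)=0$ if there is no such $j$. The depth depends only on the homotopy class in $H_+$. The mirror definition gives $\dep_-$ for loops in $H_-$.

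The two theorems rest on the following statements.

\begin{keylemma}\label{key1}
Let $4\le l\le50$, let $A$ be a disk or an annulus, and let $\Phi\colon A\to M$ be a map. Suppose that each boundary loop either lies in the interior of $H_+$ and has $\dep_+<l-3$, or lies in the interior of $H_-$ and has $\dep_-<51-l$. If $A$ is an annulus, suppose also that these loops are not null-homotopic in $M$. Then $\Phi|_{\partial A}$ extends to a map $A\to M-\Sigma$.
\end{keylemma}

\begin{keylemma}\label{key2}
Let $\gamma$ be a simple loop with $\dep_+(\gamma)\ge j\ge11$. Then there is $\varphi\in G_+$ such that $h(\varphi\gamma)\le h(\gamma)$ and $\varphi\gamma$ is horizontal at level $j-8$.
\end{keylemma}

\begin{proof}[Proof of Theorem \ref{main1} assuming the key lemmas]
Call a $G$-orbit of simple loops \emph{upper} if it contains a loop with $\dep_+<47$, and \emph{lower} if it contains a loop with $\dep_-<47$.

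We claim that an orbit which is not upper contains a loop with $\dep_-<24$. Suppose not, and choose $\gamma$ in the orbit with least $h$. Key Lemma \ref{key2} gives $\gamma_1$ in the orbit that is horizontal at level $39$ and has $h(\gamma_1)\le h(\gamma)$. Its mirror gives $\gamma_2$ in the orbit that is vertical at level $38$ and has $v(\gamma_2)\le v(\gamma_1)$. Then $h(\gamma_2)<h(\gamma)$ by Lemma \ref{horizontal}(3), a contradiction. Likewise, an orbit which is not lower contains a loop with $\dep_+<24$. In particular, every orbit is upper or lower.

Suppose that $\gamma$ is null-homotopic in $M$. By Key Lemma \ref{key1} with $l=50$ or $l=4$, some loop in its orbit is null-homotopic in $H_+$ or $H_-$. That loop is a meridian by Dehn's lemma. This proves the nontrivial half of (3).

Suppose that $\gamma$ and $\gamma'$ are homotopic in $M$ and not null-homotopic. If their orbits are both upper or both lower, then Key Lemma \ref{key1} with $l=50$ or $l=4$ gives the conclusion of (1). Otherwise one orbit is not upper and the other is not lower. Then one contains a loop with $\dep_-<24$, and the other a loop with $\dep_+<24$. Key Lemma \ref{key1} with $l=27$ yields an annulus in $M-\Sigma$ joining $H_-$ to $H_+$, which is absurd. This proves the nontrivial half of (1).

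Finally, (2) follows from (1), (3) and Theorem \ref{johannson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} assuming the key lemmas]
We use the following fact. If a mapping class fixes every oriented simple loop within distance $3$ of some loop, then it is trivial. Indeed, these loops include a chain of $2g$ curves whose complement is a disk, so the Alexander method \cite[Section 2.3]{FM} applies.

Let $c$ be a simple loop that is short at level $27$. By Proposition \ref{levels}(3), it is flat at level $26$ and steep at level $28$. Let $U$ be the set of simple loops within distance $3$ of $c$. By Lemma \ref{horizontal}, each $e\in U$ is horizontal at level $19$ and vertical at level $35$.

Each $e\in U$ has $\dep_+(e)<47$. Otherwise, by Key Lemma \ref{key2} and Lemma \ref{rigid}(3), it would be horizontal at level $39$, contrary to Lemma \ref{horizontal}(3). Similarly $\dep_-(e)<47$. By Key Lemma \ref{key1} and Lemma \ref{rigid}, no loop of $U$ is null-homotopic in $M$, and distinct oriented loops of $U$ are not homotopic in $M$.

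Let $\psi$ preserve the homotopy class in $M$ of every simple loop. The orbit of $\psi c$ is upper or lower. By Key Lemma \ref{key1}, it contains a loop homotopic to $c$ in $H_+$ or in $H_-$. By Lemma \ref{rigid}(2) and Theorem \ref{johannson}, $\psi c\in Gc$. After composing $\psi$ with an element of $G$, we have $\psi c=c$. Then $\psi$ preserves $U$, so it fixes each oriented loop of $U$, and it is trivial. This proves the first assertion, and hence $\Gamma(M,\Sigma)=G$.

Let $X_-$ be the set of loops horizontal at level $49$, and $X_+$ the set of loops vertical at level $5$. These sets are disjoint, and they contain $\beta$ and $\alpha$ respectively. Let $\gamma\in X_-$ and $\varphi\in G_+$. If $\varphi\gamma$ is horizontal at level $4$, then Lemma \ref{rigid}(3) shows first that $\varphi\gamma=\gamma$, and then that $\varphi$ fixes every oriented loop within distance $3$ of $\gamma$. So $\varphi=1$. Hence for $\varphi\ne1$ the loop $\varphi\gamma$ has a subpath that is steep at level $4$, and $\varphi\gamma\in X_+$ by Lemma \ref{horizontal}(1). In the same way, nontrivial elements of $G_-$ carry $X_+$ into $X_-$. The ping-pong lemma gives $G=G_+*G_-$.
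\end{proof}

\section{Proof of Key Lemma \ref{key1}}\label{sec:key1}

Homotope each boundary loop in $H_+$ so that it meets $D$ minimally. Its lifts then cross the lifts of $D$ exactly along its axes. Do the same in $H_-$. Make $\Phi$ transverse to $\Sigma$, let $L=\Phi^{-1}(\Sigma)$, and write $h(L)$ and $v(L)$ for the total crossing numbers of $\Phi|_L$. Among all extensions of $\Phi|_{\partial A}$, choose one that minimizes
\[
\|L\|=h(L)/\eta_l+v(L)/\nu_l ,
\]
and then the number of components of $L$.

Each component of $L$ maps to an essential loop in $\Sigma$. Otherwise it would bound a disk in $A$, on which we could redefine $\Phi$ to miss $\Sigma$. We may assume that these loops are taut. Since $\alpha$ and $\beta$ fill, it suffices to prove that $h(L)=v(L)=0$. Suppose $L\ne\emptyset$.

\subsection*{Counting ribbons}
Let $Q_\pm=\Phi^{-1}(H_\pm)$. By Lemma \ref{systole}(1) and its mirror, the total number $n$ of disk components of $Q_+$ and $Q_-$ is at most $(h(L)+v(L))/N$. Since $\chi(A)\ge0$, the negative Euler characteristics of the other components add up to at least $-n$.

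Make $\Phi|_{Q_+}$ transverse to $D$. Call the arcs of $\Phi^{-1}(D)$ \emph{chords}, and ignore its closed components. The chords cut $Q_+$ into regions. A disk region with two chords in its boundary is a \emph{rectangle}. A \emph{ribbon} is a maximal sequence of chords in which consecutive chords cobound a rectangle. A ribbon is either a strip, possibly consisting of one chord, or an entire annular component of $Q_+$.

Let $Q$ be a component of $Q_+$ containing a chord. Give a region with $p$ chord sides the index $\chi-p/2$. These indices add up to $\chi(Q)$. Rectangles have index $0$. Disks with $p=1$ have index $1/2$; let $w(Q)$ be their number. Every other region has index at most $-p/6$. So the non-rectangular regions have at most $4w(Q)-6\chi(Q)$ chord sides, and $Q$ contains at most $2w(Q)-3\chi(Q)$ strips.

A disk with $p=1$ cannot have its other side in $\partial A$, by minimality. So that side lies in $L$, and it has $v\ge N/2$ by Lemma \ref{systole}(3). The total number of strips in $Q_+$ is therefore at most
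\begin{equation}\label{eq:strips}
4v(L)/N+3n\le7\,(h(L)+v(L))/N .
\end{equation}

\subsection*{Long ribbons}
Put $k=\lceil\eta_{l+1}\rceil$. Consider $k$ consecutive rectangles in a ribbon that has at least one side in $L$. In an annular ribbon we allow them to wrap around. Let $v_0$ be the total value of $v$ on those of their sides that lie in $L$. We claim that
\begin{equation}\label{eq:long}
v_0>\nu_{l-2}.
\end{equation}
Suppose not, and lift the rectangles to the universal cover of $H_+$. Their two sides cross the same lifts of $D$, and these lifts are distinct by Lemma \ref{systole}(3).

If one side lies in $\partial A$, apply Lemma \ref{follow} with $j=l-2$ to the other side. It shows that the boundary loop has $\dep_+\ge l-3$, contrary to hypothesis.

If both sides lie in $L$, they form a band, which is parallel by Lemma \ref{band}. Suppose that the rectangles make a full turn around an annular component. Then its two boundary loops are homotopic in $\Sigma$. We redefine $\Phi$ on that component to take values in $\Sigma$, and push it into $H_-$. This reduces $\|L\|$.

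Otherwise the rectangles form an embedded disk $B$. Homotope the images of its two end chords, within $D$, to the projections of $I_0$ and $I_k$. Then $\partial B$ is null-homotopic in $\Sigma$. Redefine $\Phi$ on $B$ to take values in $\Sigma$, and push $B$ into $H_-$. This lowers $h(L)$ by at least $2(k-1)$. By \eqref{eq:thin} it raises $v(L)$ by at most $2\nu_l$. Again $\|L\|$ is reduced. This proves \eqref{eq:long}.

\subsection*{Conclusion}
Consider a ribbon with a side in $L$, and let $v_1$ be the total value of $v$ on its sides in $L$. If it is a strip, \eqref{eq:long} shows that it has at most $k(1+v_1/\nu_{l-2})$ chords. If it is an annulus, averaging \eqref{eq:long} shows that it has at most $kv_1/\nu_{l-2}$ chords. Each chord has at most two ends on $L$, and $k\le2\eta_{l+1}$. With \eqref{eq:strips} this gives
\[
h(L)\le4\eta_{l+1}\Bigl(\frac{7(h(L)+v(L))}{N}+\frac{v(L)}{\nu_{l-2}}\Bigr).
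\]
Since $N\ge K\eta_{l+1}$ and $N\ge K\nu_{l-2}$, we obtain the first of the inequalities
\[
h(L)\le16\,\frac{\eta_{l+1}}{\nu_{l-2}}\,v(L),\qquad v(L)\le16\,\frac{\nu_{l-1}}{\eta_{l+2}}\,h(L).
\]
The second is its mirror, obtained from $Q_-$ with the same $\Phi$. The product of the two coefficients is at most $256/K^2<1$. Hence $h(L)=v(L)=0$. \qed

\section{Proof of Key Lemma \ref{key2}}\label{sec:key2}

The hypothesis of Key Lemma \ref{key2} concerns only the class of $\gamma$ in $F$. We must convert it into information about the position of $\gamma$ on $\Sigma$. The tool is a connectivity property in the spirit of Whitehead's cut vertex lemma, as developed by Otal \cite{Ot}.

Let $6\le j\le53$ and $R=\lceil\eta_{j-3}\rceil$. A \emph{window} is a segment $m_0,\dots,m_R$ of $R+1$ consecutive edges of $T$. Let $\mu$ be an arc of $\beta$ with endpoints on $\alpha$ and $h(\mu)\ge\eta_j$. Call its lifts to $P$ \emph{strands}.

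\begin{lemma}\label{connect}
Let $Z$ be one of the following:
\begin{enumerate}
\item[(a)] a piece, with one boundary circle $m_0$ distinguished;
\item[(b)] the union of the $R$ pieces between consecutive circles of a window, with $m_0$ and $m_R$ distinguished.
\end{enumerate}
Call the other boundary circles of $Z$ \emph{branches}. Suppose that the branches are colored with two colors so that any two branches met by the same strand have the same color. Then all branches have the same color.
\end{lemma}

\begin{proof}
Delete $R+1$ arcs of $\beta-\alpha$ from each end of $\mu$. The remaining arc $\mu_1$ is flat at level $j-1$. Let $y$ be a path in $Z$ disjoint from the strands, and let $y^*\subset Z$ be the geodesic homotopic to it relative to its endpoints. If a lift of $\beta$ meets $Z$ in a point of a lift of $\mu_1$, then its whole intersection with $Z$ lies in a strand. Hence $y^*$ is disjoint from the lifts of $\mu_1$. By Lemma \ref{cross}, it has no subpath that is steep at level $j-2$. By Lemma \ref{systole}(3), it lies in a circle or meets each circle at most once. Thus
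\begin{equation}\label{eq:bounded}
h(y^*)\le R+1,\qquad v(y^*)<4\nu_{j-2}.
\end{equation}

Choose a smooth function $Z\to[0,1]$ that equals $0$ on the branches of one color, equals $1$ on those of the other color, and is constantly $0$ or $1$ on the intersection of each strand with $Z$. Let $Y$ be a regular level set in between. It is a properly embedded $1$-manifold that misses the strands and the branches.

By \eqref{eq:bounded}, the components of $Y$ are compact, and the closed ones are null-homotopic. An arc of $Y$ with both ends on one distinguished circle is homotopic into that circle. In case (b), any two arcs from $m_0$ to $m_R$ straighten to a band with $v<8\nu_{j-2}\le\nu_2$, which is parallel by Lemma \ref{band}. So all such arcs represent the same class in $H_1(Z,m_0\cup m_R;\ZZ/2)$. Their number is even, because $Y$ meets $m_0$ an even number of times. It follows that a path joining two branches crosses $Y$ an even number of times.
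\end{proof}

\begin{lemma}\label{whitehead}
Let $e$ be a loop in $H_+$ with $\dep_+(e)\ge6$. Let $m$ be a circle and $J\subset P$ a simple closed curve. Suppose that every axis of $e$ whose endpoints are separated by $J$ contains $m$. Then $J$ does not separate two points of $\partial F$ that lie on the same side of $m$.
\end{lemma}

\begin{proof}
Choose $\mu$ so that every strand runs along an axis of $e$. Color $\partial F$ according to the two sides of $J$, and fix a side of $m$. For $m$ and each circle $m_0$ on that side, consider the part of $\partial F$ beyond it. Since $J$ is compact, only finitely many of these parts contain both colors. If there is such a part, choose $m_0$ as far from $m$ as possible, and let $Z$ be the next piece beyond $m_0$.

The part beyond each branch of $Z$ has a single color. These parts are dense in the part beyond $m_0$, so both colors occur. By Lemma \ref{connect}(a), some axis of $e$ contains two branches of different colors. Its endpoints are separated by $J$, but it does not contain $m$. This is a contradiction.
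\end{proof}

\begin{proof}[Proof of Key Lemma \ref{key2}]
Let $n=\lceil\eta_j\rceil<N$. Choose lifts $\tilde\gamma$ and $\tilde\beta$ to $P$ whose axes contain a common segment $s_1,\dots,s_n$ of $T$. Let $\mu$ be the projection of the arc of $\tilde\beta$ from $s_1$ to $s_n$. Every strand then runs along an axis of $\gamma$.

\emph{Step 1: a meridian adapted to $\gamma$.}
Homotope the inclusion $\Sigma\to H_+$ to a map $r$, transverse to $D$, such that $r|_\gamma$ meets $D$ minimally. Lift $r$ equivariantly to $P$. For a circle $m$, take the preimage of the lift of $D$ bounded by $m$. This is a compact $1$-manifold. A lift of $\gamma$ meets it once if its axis contains $m$, and misses it otherwise.

By Lemma \ref{whitehead}, each component of this $1$-manifold either partitions $\partial F$ as $m$ does, or does not separate $\partial F$. A lift of $\gamma$ whose axis contains $m$ crosses each component of the first kind an odd number of times, and each of the second kind an even number of times. So there is exactly one component $m'$ of the first kind.

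The curves $m'$ are disjoint and equivariant, so they project to a simple loop $\alpha'$. They are nested in the same way as the circles $m$. A lift of $\gamma$ crosses $m'$ once if its axis contains $m$, and misses it otherwise. In particular,
\begin{equation}\label{eq:alphaprime}
|\gamma\cap\alpha'|\le h(\gamma).
\end{equation}

\emph{Step 2: rectangles.}
Suppose that the axes of two distinct lifts of $\gamma$ contain the same window $m_0,\dots,m_R$. These lifts cut the annulus in $S^2$ between $m_0'$ and $m_R'$ into two disks. Color each branch $m$ of the window by the disk containing $m'$. If a strand meets two branches, then a third lift of $\gamma$ joins the corresponding curves inside the annulus, so their colors agree. By Lemma \ref{connect}(b), one of the two disks contains no such curve, and hence no point of $\partial F$.

Thus the two lifts cobound a rectangle in $P$ running from $m_0'$ to $m_R'$. Any other lift of $\gamma$ that enters this rectangle runs through it from end to end. The same holds with $(\beta,\alpha)$ in place of $(\gamma,\alpha')$.

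\emph{Step 3: two homotopic simple loops.}
For $R<t<t'\le n-R$, let $f_{t,t'}\in F$ be the element taking $s_{t'}$ to $s_t$. Call $(t,t')$ a \emph{return} if the axes of $\tilde\beta$ and $f_{t,t'}\tilde\beta$ share a window containing $s_t$. By the restriction on $t$ and $t'$, we may equally well use $\tilde\gamma$ in this definition.

Returns exist. Take two points of $\alpha\cap\beta$ adjacent along $\alpha$, and follow $\beta$ from both, on the same side of $\alpha$, for $R$ steps. The two paths lift to the same window unless one of the first $R$ faces between them is not a quadrilateral. This exception occurs for at most $(12g-12)R$ choices. So the lifts of $\beta$ traverse at most $12gR$ orbits of directed windows, whereas $n-2R>12gR$.

Choose a return with $t'-t$ least, and put $f=f_{t,t'}$. Let $I$ be the arc in which $s_t$ crosses the rectangle between $\tilde\beta$ and $f\tilde\beta$. Let $u$ be the loop on $\Sigma$ formed by the projections of $I$ and of the arc of $\tilde\beta$ from $s_t$ to $s_{t'}$. Define $I'$ and $u'$ in the same way from $\tilde\gamma$ and the curves $m'$; if $f\tilde\gamma=\tilde\gamma$, then $I'$ is a point. The loops $u$ and $u'$ represent the same nontrivial element of $F$, so they are homotopic in $H_+$.

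Both loops are simple. If the crossing at a time $a$ with $t<a<t'$ projected into the closing arc, then by Step 2 the pair $(t,a)$ would be a shorter return. If the crossings at two intermediate times had the same projection, those times would form a shorter return.

Every lift of $\beta$ meeting $I$ runs through the rectangle. So Lemma \ref{grid} gives $v(u)\le\nu_{j-4}$. By Proposition \ref{levels}(3), the geodesic homotopic to $u$ has $h>K\eta_{j-5}$. Hence $t'-t>K\eta_{j-5}$, and this geodesic is flat at level $j-5$.

We have $fs_{t'-1}\ne s_{t+1}$, since otherwise $(t+1,t'-1)$ would be a shorter return. So, after the closing arcs are pushed slightly off $\alpha$ and $\alpha'$, the lifts of $u$ cross the circles $m$ without backtracking, and the lifts of $u'$ cross the curves $m'$ without backtracking. In particular, an axis of $u$ contains $s_{t+1},\dots,s_{t'-1}$, and $\dep_+(u)\ge j-5\ge6$.

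\emph{Step 4: the mapping class.}
By Lemma \ref{horizontal}(1), $u$ is horizontal at level $j-6\ge5$. By Lemma \ref{rigid}(2) and Theorem \ref{johannson}, there is $\varphi\in G_+$ with $\varphi u'=u$. It has a lift $\tilde\varphi$ to $P$ that commutes with $F$ and fixes $\partial F$ pointwise.

Let $m''$ be the closed geodesic homotopic to $\tilde\varphi(m')$. It partitions $\partial F$ as $m$ does. A geodesic lift of $u$ meets $m$ or $m''$ only if its axis contains $m$. Suppose that $m''$ crosses $m$. Take an arc of $m''$ with endpoints on $m$ and interior on one side of $m$, and close it by an arc of $m$ to a simple closed curve $J$. Geodesics form no bigons, so $J$ separates two points of $\partial F$ on that side of $m$. This contradicts Lemma \ref{whitehead} applied to $u$.

So $m''$ does not cross $m$, and no point of $\partial F$ lies between them. Hence $m''=m$ and $\varphi\alpha'=\alpha$. By \eqref{eq:alphaprime}, $h(\varphi\gamma)\le h(\gamma)$.

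\emph{Step 5: the loop $\varphi\gamma$ is horizontal.}
Put $k=t'-t-1$. Suitable lifts of $\gamma$ and $u'$ to $\HH^2$ cross $k$ common consecutive lifts of $\alpha'$, each exactly once. So geodesic lifts of $\varphi\gamma$ and $u$ cross $k$ common consecutive $\alpha$-lines. Let $\sigma$ and $\tau$ be their respective segments across these lines. As $k\le h(u)$, we have $v(\tau)\le\nu_{j-4}$.

Consider a $\beta$-line that crosses the middle third of $\sigma$ and misses $\tau$. It separates $\tau$ from the first third or from the last third of $\sigma$. So it crosses all the $\alpha$-lines met by that third, of which there are at least $\eta_{j-5}$. By Lemma \ref{grid}, there are fewer than $2\nu_{j-6}$ such $\beta$-lines. The middle third of $\sigma$ therefore has $v\le\nu_{j-7}$, and it is flat at level $j-7$. By Lemma \ref{horizontal}(1), $\varphi\gamma$ is horizontal at level $j-8$.
\end{proof}

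\section{Application to end invariants}\label{sec:ends}

By \cite{He} and the geometrization theorem, $M$ is hyperbolic. Let $\rho\colon\pi_1(\Sigma)\to PSL(2,\mathbb{C})$ be the representation induced by its holonomy. The curve graph $\mathcal{C}$ of $\Sigma$ is Gromov hyperbolic \cite{MM1}.

Adapting the definition of Bowditch \cite{Bo1} and of Tan, Wong and Zhang \cite{TWZ}, call $\xi\in\partial\mathcal{C}$ an \emph{end invariant} of $\rho$ if it is the limit of a sequence of simple loops whose images under $\rho$ have bounded translation length. Let $\mathcal{E}(\rho)$ be the set of end invariants. Let $\Lambda(G)\subset\partial\mathcal{C}$ be the set of limit points of a $G$-orbit. The following is the higher genus form of the description of end invariants in \cite{LS3}.

\begin{theorem}\label{main3}
If the Hempel distance is at least $15000$, then $\mathcal{E}(\rho)=\Lambda(G)$.
\end{theorem}

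\begin{proof}
The loops of $G\alpha$ have translation length $0$, so $\Lambda(G)\subset\mathcal{E}(\rho)$.

Conversely, let $\gamma_n\to\xi$ have bounded translation length. As $M$ is closed, we may assume that all $\gamma_n$ are homotopic in $M$. By Theorem \ref{main1}(2), each $\gamma_n$ lies in $G\gamma_1$ or within distance $2$ of $G\Delta$. Hence $\xi$ is the limit of a sequence $c_n\in G\Delta$.

The Dehn twist $\tau_n$ about $c_n$ belongs to $G$. By the bounded geodesic image theorem \cite[Theorem 3.1]{MM2}, for a large exponent $k_n$ every geodesic from $\alpha$ to $\tau_n^{k_n}\alpha$ passes within distance $1$ of $c_n$. So $\tau_n^{k_n}\alpha\to\xi$, and $\xi\in\Lambda(G)$.
\end{proof}

\section{Further discussion}\label{sec:discussion}

The method also gives a Freiheitssatz: \emph{every proper free factor of $\pi_1(H_\pm)$ injects into $\pi_1(M)$.} An element of such a factor of $\pi_1(H_+)$ is represented by a loop $e$ missing some meridian disk. Let $J$ be a lift of the boundary of that disk. It separates $\partial F$, but it separates the endpoints of no axis of $e$. If $\dep_+(e)\ge6$, then Lemma \ref{whitehead} shows that $J$ partitions $\partial F$ in the same way as every circle, which is impossible. So Key Lemma \ref{key1} applies to $e$.

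It follows that the hypothesis of Theorem \ref{main1}(2) is needed when $g\ge3$. Take a separating simple loop that represents the commutator of two elements of a basis of $\pi_1(H_+)$ and is disjoint from a nonseparating meridian. Its band sum with that meridian is nonseparating. The two loops are homotopic and nontrivial in $M$, but they lie in different $G$-orbits. So, in contrast with \eqref{eq:LS}, homotopies within one handlebody must appear in the classification.

We have made no attempt to optimize the constant $15000$. By \cite{KS}, Theorem \ref{main2} fails for some splittings of distance at most $2$. We have also not treated bridge surfaces, and we do not obtain a McShane identity in higher genus.

\begin{question}
Do Theorems \ref{main1} and \ref{main2} hold for every splitting of distance at least $3$? Do they hold for bridge surfaces of large distance, and is there then a convergent series over $G$-orbits that computes the cusp shape?
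\end{question}

\end{document}
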